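\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cR}{\mathcal R}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\step}[1]{\medskip\noindent$\bullet$ {\bf #1}}
\newcommand{\topic}[1]{\bigskip\noindent{\bf #1}}

\title[Non-uniqueness of the inviscid limit]
{Non-uniqueness of the inviscid limit and failure of Liu's entropy condition for barotropic Navier-Stokes equations}
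\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the inviscid limit of the one-dimensional barotropic Navier-Stokes equations need not be unique, even away from vacuum, and need not satisfy the entropy conditions of Lax and Liu. We construct a smooth strictly decreasing pressure and a smooth positive viscosity for which the Riemann data of an ordinary Lax shock have two different inviscid limits: the shock itself, and a pattern of three shocks. The fastest of the three is undercompressive and has no traveling wave. It is realized by an exact solution which is periodic in time in the frame of the shock. This solution also shows that the large-time behavior is not always described by the classical Riemann solution. The pressure is not convex and the viscosity depends on the density. Outside an arbitrarily short interval they coincide with a $\gamma$-law and a constant.
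\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study a viscous barotropic fluid on the line. With $x$ the Lagrangian mass variable, its specific volume $v>0$ and velocity $u$ satisfy
\begin{equation}\label{NS}
\left\{\begin{aligned}
&v_t-u_x=0,\\
&u_t+p(v)_x=\nu\Big(\mu(v)\frac{u_x}{v}\Big)_x .
\end{aligned}\right.
\end{equation}
Here $\nu>0$ is a parameter, and $p,\mu$ are smooth functions with $p'<0$ and $\mu>0$. We write $U=(v,u)$. Setting $\nu=0$ gives the Euler equations
\begin{equation}\label{E}
v_t-u_x=0,\qquad u_t+p(v)_x=0,
\end{equation}
and we are interested in the Riemann data
\begin{equation}\label{Ei}
U(0,x)=U_-\ \text{ for }x<0,\qquad U(0,x)=U_+\ \text{ for }x>0 .
\end{equation}
The scaling $(t,x)\mapsto(t/\nu,x/\nu)$ reduces \eqref{NS} to the case $\nu=1$. The limits $t\to\infty$ and $\nu\to0$ are therefore two forms of one question: which weak solution of \eqref{E}--\eqref{Ei} does the viscosity select?

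\topic{Riemann problem for the inviscid model:}
System \eqref{E} is strictly hyperbolic, with speeds $\lambda_1=-\sqrt{-p'(v)}$ and $\lambda_2=\sqrt{-p'(v)}$. The mechanical energy is a strictly convex entropy. A jump of speed $\sigma$ from a left state $U_l$ to a right state $U_r$ is a weak solution when
\begin{equation}\label{RH}
u_r-u_l=-\sigma(v_r-v_l),\qquad p(v_r)-p(v_l)=-\sigma^2(v_r-v_l).
\end{equation}
For $\sigma>0$, the Lax condition is $\lambda_2(v_r)<\sigma<\lambda_2(v_l)$. When $p$ is not convex, the energy inequality does not single out one solution of the Riemann problem. The accepted criterion is that of Wendroff \cite{We} and Liu \cite{Liu}. If $\hat p$ is the affine function that agrees with $p$ at $v_l$ and $v_r$, it reads
\begin{equation}\label{Liu}
\sigma\,(v_r-v_l)\big(\hat p(v)-p(v)\big)\ge0\qquad\text{for all $v$ between $v_l$ and $v_r$}.
\end{equation}
We call a Riemann solution \emph{classical} if all its jumps satisfy \eqref{Liu}.

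The justification of \eqref{Liu} follows an idea of Gelfand \cite{Ge}; see \cite[Chapter 8]{Da}. Whatever $\mu$ is, a jump is the limit of traveling waves of \eqref{NS} exactly when \eqref{Liu} holds with strict inequality between the end points. This leads one to expect that inviscid limits of \eqref{NS}, and its large-time states, are always classical.

\topic{Previous results for the viscous model:}
For scalar equations this expectation is correct; the large-time theory began with Il'in and Oleinik \cite{IO}. For \eqref{NS}, Matsumura and Nishihara proved the stability of viscous shocks \cite{MN85} (see also Goodman \cite{Go}) and of rarefactions \cite{MN86}. Kang, Vasseur and Wang \cite{KVW} proved the stability of the superposition of a weak shock and a weak rarefaction, and observed that their theorem holds for every $\mu>0$ and every $p$ with $p'<0<p''$. For convex $p$ and general $\mu$, He and Huang \cite{HH} treated single shocks of any strength under zero-mass perturbations. Zhang and Zhao \cite{ZZ} recently treated large perturbations of weak shocks. Stability theorems for non-convex laws go back to Kawashima and Matsumura \cite{KM}; see \cite{HWZ} for a recent result on composite waves. All these non-convex results concern shocks satisfying \eqref{Liu}.

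The known results on the inviscid limit point the same way. For strictly hyperbolic systems with artificial viscosity and data of small variation, Bianchini and Bressan \cite{BB} showed that the limit is unique and satisfies Liu's condition, without any convexity assumption. For \eqref{NS} with a $\gamma$-law and suitable power-law viscosities, Kang and Vasseur \cite{KV} proved that weak shocks are unique among inviscid limits, and Chen, Kang and Vasseur \cite{CKV} extended this to small $BV$ solutions.

\topic{The case of a general pressure and viscosity:}
Shocks violating \eqref{Liu} are known to appear when dispersion or capillarity is added to the viscosity \cite{JMS,LeF}. Several Riemann solutions with viscous profiles can also coexist for systems that change type \cite{AMPZ}. Those examples rest on additional traveling waves, and \eqref{NS} has none. Our main theorem shows that the expectation is nevertheless false for \eqref{NS}.

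\begin{theorem}\label{thm:main}
Let $\gamma>1$ and $0<\eps<1$. There exist $p,\mu\in C^\infty(0,\infty)$ with $p'<0$, $\mu>0$ and
\[
p(v)=v^{-\gamma},\qquad \mu(v)=1\qquad\text{for }|v-1|\ge\eps,
\]
and states $U_-,U_m,U_*,U_+$, such that the following holds.
\begin{enumerate}[\rm(i)]
\item \emph{A shock without a traveling wave.} The jump from $U_*$ to $U_+$ satisfies \eqref{RH} with $\sigma=1$. It violates Liu's condition \eqref{Liu}, and it is undercompressive: $\lambda_2(v_*)<1$ and $\lambda_2(v_+)<1$. No traveling wave connects $U_*$ to $U_+$. However, \eqref{NS} with $\nu=1$ has a $C^2$ solution
\[
U(t,x)=\mathbf U(t,x-t),\qquad \mathbf U(t+2\pi,\xi)=\mathbf U(t,\xi),
\]
where $\mathbf U$ tends to $U_*$ as $\xi\to-\infty$ and to $U_+$ as $\xi\to+\infty$, exponentially and uniformly in $t$.

\item \emph{Two inviscid limits for the same data.} The jump from $U_-$ to $U_+$ is a shock of positive speed satisfying the Lax condition and the strict form of \eqref{Liu}. Denote this solution of \eqref{E}--\eqref{Ei} by $U_{\rm I}$. The same Riemann problem has a second weak solution
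\[
U_{\rm II}(t,x)=\begin{cases}
U_-,& x<\sigma_1t,\\
U_m,& \sigma_1t<x<\sigma_2t,\\
U_*,& \sigma_2t<x<t,\\
U_+,& x>t,
\end{cases}
\qquad \sigma_1<0<\sigma_2<1 .
\]
For all small $\nu$ there are strong solutions $U^\nu_{\rm I}$ and $U^\nu_{\rm II}$ of \eqref{NS} on $[0,T_\nu]$, where $T_\nu\to\infty$ as $\nu\to0$, such that for every $T>0$,
\[
\lim_{\nu\to0}\ \sup_{0\le t\le T}\Big(\|U^\nu_{\rm I}(t)-U_{\rm I}(t)\|_{L^2(\R)}+\|U^\nu_{\rm II}(t)-U_{\rm II}(t)\|_{L^2(\R)}\Big)=0 .
\]
In particular, both families of initial data converge in $L^2$ to \eqref{Ei}.
\end{enumerate}
All these solutions satisfy $|v-1|<\eps$ and $|u|<\eps$.
\end{theorem}

\begin{remark}
The solution in {\rm(i)} is global, and its initial value differs from the end states by $H^1$ functions on the two half-lines. As $t\to\infty$, $U(t,st)$ tends to $U_*$ for $s<1$ and to $U_+$ for $s>1$. It therefore does not approach the viscous version of a classical Riemann solution, even after shifts of size $o(t)$ such as those in \cite{KVW}.
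\end{remark}

\begin{remark}
The amplitude is small, but $p''$ and $\mu'$ become large as $\eps\to0$. There is thus no conflict with small-data theorems, whose thresholds depend on the constitutive functions.
\end{remark}

\begin{remark}
The functions $p$ and $\mu$ are constructed for the purpose, and the variation of $\mu$ is used in an essential way. We do not know whether the theorem can hold with constant $\mu$. The initial data of $U^\nu_{\rm II}$ are also specially chosen. We do not claim that the periodic solution is stable.
\end{remark}

\topic{The mechanism:}
Take $\nu=\sigma=1$, and let $B'=\mu(v)/v$ and $f=\hat p-p$. A traveling wave solves $B(V)_\xi=f(V)$, so it cannot increase through an interval on which $f<0$. A time-periodic solution obeys only the average of this equation over a period,
\begin{equation}\label{avg}
\av{B(v)}_\xi=\av{f(v)} .
\end{equation}
If $v$ oscillates enough, the right-hand side can be positive although $f(\av v)<0$. The mean value can then cross the forbidden interval. Since there is no external force, the shock has to produce the oscillation itself.

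The proof has three parts. We first construct a classical viscous shock whose linearization has the eigenvalue $i$. The eigenfunction contains an acoustic wave that leaves the shock and is damped much more slowly than the profile converges to its left state. Far behind the shock, a very small oscillation therefore dominates the profile.

Next, we change the pressure at exactly that small scale, so that \eqref{Liu} and the Lax condition both fail. The change is not a small perturbation of the tail of the solution, but its effect there is described by an averaged ordinary differential equation. A fixed point argument couples this equation to the rest of the shock.

Finally, we prove that steady or periodic shocks with distinct speeds can be superposed in the inviscid limit, with no stability assumption. This produces $U^\nu_{\rm II}$.

Several ingredients come from earlier work. Hopf bifurcation from viscous shocks was analyzed, under spectral hypotheses, by Texier and Zumbrun \cite{TZ} and by Sandstede and Scheel \cite{SS}. Barker, Freist\"uhler and Zumbrun \cite{BFZ} found imaginary eigenvalues numerically for an artificial $3\times3$ system. We use the Evans function (see \cite{GZ}) and, as in \cite{HH}, the anti-derivative of the effective velocity of Shelukhin and Bresch--Desjardins. The non-monotone shape of $U_{\rm II}$ is familiar from the theory of nonclassical shocks \cite{LeF}.

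\medskip
Section \ref{sec:prelim} contains the reduced form of the equations and a constant-coefficient estimate. In Section \ref{sec:setup} we state Propositions \ref{prop:front} and \ref{prop:glue} and deduce the theorem from them. The linear construction is in Section \ref{sec:linear}. The two propositions are proved in Sections \ref{sec:front} and \ref{sec:glue}.

\section{Preliminaries}\label{sec:prelim}

Except in Section \ref{sec:end}, we take $\nu=1$, write $b=\mu(v)/v$, and consider
\begin{equation}\label{NSb}
v_t-u_x=0,\qquad u_t+p(v)_x=(b(v)u_x)_x ,
\end{equation}
with $p,b$ smooth on all of $\R$, $p'<0$ and $b>0$. An affine change of variables will restore $v>0$ at the end. Let $B$ be a primitive of $b$.

\subsection{Traveling waves and fronts}
A traveling wave of speed $\sigma\ne0$ from $U_l$ to $U_r$ satisfies \eqref{RH}. Along it $u+\sigma v$ is constant, and its volume $V$ solves
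\begin{equation}\label{TW}
\sigma B(V)'=\hat p(V)-p(V).
\end{equation}
It exists if and only if \eqref{Liu} is strict between $v_l$ and $v_r$. It converges exponentially if $v_l$ and $v_r$ are simple zeros of $\hat p-p$.

A \emph{front} of speed $\sigma$ from $U_l$ to $U_r$ is a $C^2$ solution $\mathbf U(t,x-\sigma t)$ of \eqref{NSb} with two properties. First, $\mathbf U(t,\xi)$ is periodic in $t$. Second, $\mathbf U-U_l$ for $\xi\le0$, and $\mathbf U-U_r$ for $\xi\ge0$, are $O(e^{-c|\xi|})$ for some $c>0$, together with their derivatives of order at most two. Exponentially convergent traveling waves are fronts.

\subsection{A reduced system for periodic solutions}
In the rest of this section, and in Sections \ref{sec:linear} and \ref{sec:front}, we work in the frame of speed $1$ and write $x$ for $x-t$. Thus $\partial_t$ in \eqref{NSb} becomes $\partial_t-\partial_x$. Let $\T=\R/2\pi\Z$, let $\av{\cdot}$ be the average over $t\in\T$, and let $Pg=g-\av g$. We use the Banach algebra
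\[
\cH=H^5(\T\times\R;\R).
\]
Put $f(v)=-v-p(v)$. Suppose that $v,A,\Phi$ satisfy
\begin{equation}\label{R}
A_x=\Phi_t,\qquad \Phi_x=Pv,\qquad B(v)_x-B(v)_t=2\Phi_t-A_t+f(v).
\end{equation}
Then $v$ and $u=-v+\Phi_t$ solve \eqref{NSb}. Indeed $u_x=(\partial_t-\partial_x)v$ and $(\partial_t-\partial_x)u=(v-2\Phi_t+A_t)_x$, so the momentum equation is the $x$-derivative of the last equation in \eqref{R}.

We linearize \eqref{R} at a traveling wave $V$ in the unknown $q=B(v)-B(V)$. With $k(x)=-p'(V(x))$ and $\beta(x)=1/b(V(x))$, and with sources $S_1,S_2$, this gives
\begin{equation}\label{L}
\left\{\begin{aligned}
&A_x=\Phi_t,\qquad \Phi_x=P(\beta q+S_1),\qquad \av A=\av\Phi=0,\\
&q_x-q_t=2\Phi_t-A_t+(k-1)\beta q+S_2 .
\end{aligned}\right.
\end{equation}
For time dependence $e^{\lambda t}$ with $\lambda=in\neq0$, the column $X=(A,\Phi,q)$ solves
\begin{equation}\label{ODE}
X'=\cA X+(0,S_1,S_2),\qquad
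\cA=\begin{pmatrix}0&\lambda&0\\0&0&\beta\\-\lambda&2\lambda&\lambda+(k-1)\beta\end{pmatrix}.
\end{equation}
The function $\Psi=A-\Phi-q$ is the anti-derivative of the perturbation of the effective velocity $u-B(v)_x$. It satisfies
\begin{equation}\label{Psi}
\Psi'=\lambda\Psi-k\beta q-S_1-S_2 .
\end{equation}

\subsection{Constant coefficients}
Let $k$ and $b=1/\beta$ be positive constants. The eigenvalues $\zeta$ of $\cA$ are the roots of
\begin{equation}\label{roots}
(\lambda-\zeta)^2-k\zeta^2-b(\lambda-\zeta)\zeta^2=0 .
\end{equation}
Right and left eigenvectors are
\begin{equation}\label{eigvec}
(\lambda/\zeta,\ 1,\ b\zeta)\qquad\text{and}\qquad(1,\ \lambda/\zeta-2,\ -\zeta/\lambda).
\end{equation}
Suppose that $\re\lambda\ge0$ and $\lambda\neq0$. There is no root $\zeta=i\xi$ with $\xi$ real: it would be nonzero, and $y=\lambda-i\xi$ would solve $y^2+b\xi^2y+k\xi^2=0$, forcing $\re y<0$. For large real $\lambda$ the roots are asymptotic to $\lambda$ and $\pm\sqrt{\lambda/b}$. By continuity, exactly one root has negative real part. We call it the \emph{stable} root.

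At $\lambda=in$, $\zeta=i\xi$, the left-hand side of \eqref{roots} is
\[
\Delta(n,\xi)=k\xi^2-(n-\xi)^2+ib(n-\xi)\xi^2 .
\]
This is the symbol of $\mathcal L=(\partial_t-\partial_x)^2-k\partial_x^2-b(\partial_t-\partial_x)\partial_x^2$. The equation $\mathcal Lv=0$ holds wherever a solution of \eqref{NSb} takes values in an interval on which $-p'=k$ and $b$ are constant.

\begin{lemma}\label{lem:symbol}
There is $c_*=c_*(k,b)>0$ such that
\begin{equation}\label{strip}
|\Delta(n,\xi)|\ge c_*(n^2+|\xi|^2)\qquad\text{for } n\in\Z\setminus\{0\},\quad |\im\xi|\le c_* .
\end{equation}
If $k\ge1$ and $b\le1$, then $\xi^2/|\Delta(n,\xi)|\le3/b$ for real $\xi$ and $n\ne0$.
\end{lemma}

\begin{proof}
Let $\xi$ be real and $y=n-\xi$, so that $|y|+|\xi|\ge1$. If $y^2\ge2k\xi^2$ or $y^2\le k\xi^2/2$, then $|\re\Delta|\ge c(y^2+\xi^2)$. Otherwise $|y|$ and $|\xi|$ are comparable and bounded below, and $|\im\Delta|\ge c(y^2+\xi^2)$. This proves \eqref{strip} for real $\xi$. All $\xi$-derivatives of the polynomial $\Delta$ are $O(n^2+\xi^2)$, so the bound extends to a strip.

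For the last claim, if $|y|\ge|\xi|/2$ then $|y|\ge1/3$ and $|\im\Delta|\ge b\xi^2/3$. If $|y|<|\xi|/2$ then $\re\Delta\ge3\xi^2/4$.
\end{proof}

\section{Set-up of the problem, and proof of Theorem \ref{thm:main}}\label{sec:setup}

\subsection{The two main propositions}
The first proposition provides the oscillating shock.

\begin{proposition}\label{prop:front}
There exist $p,b\in C^\infty(\R)$ with $p'<0$ and $b>0$, and numbers $0<v_0<v_+$, such that $f(v)=-v-p(v)$ satisfies
\begin{equation}\label{shape}
\begin{gathered}
f(0)=f(v_0)=f(v_+)=0,\qquad f<0\ \text{on }(0,v_0),\qquad f>0\ \text{on }(v_0,v_+),\\
f'(0)<0,\qquad f'(v_0)>0,\qquad f'(v_+)<0,\qquad f''(v_0)>0,
\end{gathered}
\end{equation}
and \eqref{NSb} has a front of speed $1$ and period $2\pi$ from $U_*=(0,0)$ to $U_+=(v_+,-v_+)$.
\end{proposition}

The second holds for arbitrary $p$ and $b$. Let $U_1,\dots,U_N$ be fronts with speeds $\sigma_1<\dots<\sigma_N$, where $U_j$ goes from a state $\bar U_{j-1}$ to a state $\bar U_j$. For $d>0$ set
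\begin{equation}\label{sup}
\wt U(t,x)=\bar U_0+\sum_{j=1}^N\big(U_j(t,x-jd)-\bar U_{j-1}\big).
\end{equation}

\begin{proposition}\label{prop:glue}
Fix $\kappa>0$ and let $d=\kappa T$. For all large $T$, \eqref{NSb} has a solution $U$ on $[0,T]$ such that $U-\wt U\in C([0,T];H^1(\R))$, $u-\wt u\in L^2(0,T;H^2(\R))$, and
\[
\sup_{0\le t\le T}\|U(t)-\wt U(t)\|_{H^1(\R)}\longrightarrow0\qquad\text{as }T\to\infty .
\]
\end{proposition}

We now prove the theorem, assuming both propositions. For the jump from $U_*$ to $U_+$ we have $\hat p-p=f$ and $\lambda_2^2=1+f'$. So \eqref{shape} shows that this jump violates \eqref{Liu} and is undercompressive. A traveling wave between these states would have speed $1$ by \eqref{RH}, and is excluded by \eqref{TW}. This is (i), up to the normalization made in Section \ref{sec:end}.

\subsection{Construction of the two Riemann solutions}
For $s$ near $v_0$, define
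\[
\begin{aligned}
\sigma^-(s)&=\sqrt{1+f(s)/s},& u^-(s)&=-\sigma^-(s)\,s,\\
\sigma^+(s)&=\sqrt{1-f(s)/(v_+-s)},& u^+(s)&=-v_++\sigma^+(s)(v_+-s).
\end{aligned}
\]
The jump from $(s,u^-(s))$ to $U_*$ satisfies \eqref{RH} with speed $\sigma^-(s)$. The jump from $(s,u^+(s))$ to $U_+$ satisfies it with speed $\sigma^+(s)$.

At $s=v_0$, both jumps have $\hat p-p=f$. By \eqref{shape}, both satisfy the strict form of \eqref{Liu}, with simple zeros at the end points. These properties persist for $s$ in an interval $[s_0,v_0]$ with $0<s_0<v_0$. In particular, both jumps satisfy the Lax condition and have exponentially convergent traveling waves. Since $p''(v_0)<0$ and $(u^+)'(v_0)=-1-f'(v_0)/2<0$, we may also assume that $p''<0$ and $(u^+)'<0$ on $[s_0,v_0]$.

The inequality $\sqrt{1+z}<1+z/2$ for $z\neq0$ gives
\[
u^-(s)>-s-\tfrac12f(s)>u^+(s)\qquad\text{for }s_0\le s<v_0,
\]
while $u^-(v_0)=u^+(v_0)<u^+(s_0)$. Choose $v_m\in(s_0,v_0)$ so close to $v_0$ that $u^-(v_m)<u^+(s_0)$. The function
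\[
s\longmapsto u^-(v_m)-u^+(s)-\sqrt{(p(s)-p(v_m))(v_m-s)}
\]
is negative at $s_0$ and positive at $v_m$. Let $v_-\in(s_0,v_m)$ be a zero, and put
\[
U_-=(v_-,u^+(v_-)),\qquad U_m=(v_m,u^-(v_m)).
\]
The jump from $U_-$ to $U_m$ then satisfies \eqref{RH} with a speed $\sigma_1<0$. Since $p''<0$ on $[v_-,v_m]$, it has an exponentially convergent traveling wave by \eqref{TW}.

We have thus found a single traveling wave from $U_-$ to $U_+$, of speed $\sigma^+(v_-)$. We have also found a chain of three fronts
\[
U_-\longrightarrow U_m\longrightarrow U_*\longrightarrow U_+,
\]
with speeds $\sigma_1<0<\sigma_2<1$, where $\sigma_2=\sigma^-(v_m)$.

\subsection{Inviscid limits, and end of the proof of Theorem \ref{thm:main}}\label{sec:end}
Let $U^\nu_{\rm I}$ be the single traveling wave evaluated at $(t/\nu,x/\nu)$. Its $L^2$ distance from $U_{\rm I}(t)$ is $C\sqrt\nu$.

For the second family, fix an integer $j\geq1$. Apply Proposition \ref{prop:glue} to the three fronts, with $\kappa=j^{-2}$ and $T=j/\nu$. There is $\nu_j>0$ such that, for $\nu\le\nu_j$, the solution $U$ exists and is within $1/j$ of $\wt U$ in $H^1$. Moreover $\|\wt U(t)-U_{\rm II}(t)\|_{L^2}^2\le C(1+d)$, with $C$ independent of $j$. Since $\nu d=1/j$, the function $U^\nu_{\rm II}(t,x)=U(t/\nu,x/\nu)$ satisfies
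\[
\sup_{0\le t\le j}\|U^\nu_{\rm II}(t)-U_{\rm II}(t)\|_{L^2}^2\le C(\nu+1/j).
\]
Let $T_\nu=j(\nu)$ tend to infinity so slowly that $\nu\le\nu_{j(\nu)}$. This gives the convergence in (ii).

All the solutions constructed take values in one bounded set. System \eqref{NSb} is preserved if we replace $(v,u)$ by $(1+\epsilon v,\epsilon u)$, and $p,b$ by
\[
1+\epsilon\,p\big((\cdot-1)/\epsilon\big),\qquad b\big((\cdot-1)/\epsilon\big).
\]
Wave speeds and admissibility conditions are unchanged. On the range of the new solutions, both the volume and the pressure are $1+O(\epsilon)$. For $\epsilon\ll\eps$ we can therefore redefine $p$ and $\mu=vb$ outside a neighborhood of this range, keeping $p'<0$ and $\mu>0$, so that they equal $v^{-\gamma}$ and $1$ for $|v-1|\ge\eps$. This completes the proof. \qed

\section{A viscous shock with an imaginary eigenvalue}\label{sec:linear}

In this section we prescribe $k$ and $b=1/\beta$ as functions of $x$. The corresponding constitutive laws are recovered in Section \ref{sec:laws}.

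\subsection{The Evans function and high frequencies}
Assume that $k,b$ are bounded above and below by positive constants, and are constant near each of $\pm\infty$. Fix $\lambda=in\ne0$. Let $X$ be a solution of $X'=\cA X$ which, near $+\infty$, is a nonzero multiple of the stable eigenvector. Let $\ell=(\ell_1,\ell_2,\ell_3)$ be a solution of $\ell'=-\ell\cA$ which, near $-\infty$, is a nonzero multiple of the left eigenvector of the stable root. The Evans function
\[
E(\lambda)=\ell(x)X(x)
\]
does not depend on $x$. It vanishes exactly when $X$ also decays at $-\infty$.

The limiting matrices are hyperbolic and their stable spaces have the same dimension. Hence $\partial_x-\cA:H^1\to L^2$ is Fredholm of index zero (see \cite{Pa}). It is invertible if $E(\lambda)\ne0$. If $E(\lambda)=0$, its kernel is spanned by $X$, the row $\ell$ decays exponentially at both ends, and the range is $\{S:\int\ell S\,dx=0\}$.

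\begin{lemma}\label{lem:high}
There are $\Lambda$ and $C$, depending only on the upper and lower bounds of $k,b$ and on the total variation of $k\beta$, with the following property. If $|n|\ge\Lambda$, every $H^1$ solution of \eqref{ODE} satisfies $\|X\|_{L^2}\le C\|(S_1,S_2)\|_{L^2}$. In particular $E(in)\ne0$.
\end{lemma}

\begin{proof}
Write $\|\cdot\|$ for the $L^2$ norm, $S=(S_1,S_2)$, and $Q=\|\Psi\|+\|S\|$. We have $A'=\lambda\Phi$ and
\[
A''=\lambda\beta(A-\Phi-\Psi)+\lambda S_1 .
\]
Multiply by $\bar A$, integrate, and take the modulus. Since $\lambda$ is imaginary,
\[
|n|\,\|\Phi\|^2+\|A\|^2\le C(\|\Phi\|+Q)\|A\| .
\]
For large $|n|$ this gives
\[
\|A\|+\|q\|+|n|^{1/2}\|\Phi\|\le CQ,\qquad \|A'\|\le C|n|^{1/2}Q,\qquad \|A\|_{L^\infty}\le C|n|^{1/4}Q .
\]
By \eqref{Psi}, $(|\Psi|^2)'=-2\re\big((k\beta q+S_1+S_2)\bar\Psi\big)$. Hence $\|\Psi\|_{L^\infty}\le CQ$. Integrating the same identity over $\R$ and inserting $q=A-\Phi-\Psi$, we get
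\[
\int k\beta|\Psi|^2\le\Big|\int k\beta A\bar\Psi\Big|+C|n|^{-1/2}Q^2+C\|S\|\|\Psi\| .
\]
In the first term on the right, substitute $\Psi=\lambda^{-1}(\Psi'+k\beta q+S_1+S_2)$ and integrate by parts. As $k\beta$ has bounded variation, this term is at most
\[
C|n|^{-1}\big(\|A'\|\|\Psi\|+\|A\|_{L^\infty}\|\Psi\|_{L^\infty}+Q^2\big)\le C|n|^{-1/2}Q^2 .
\]
For large $|n|$ we conclude that $\|\Psi\|\le C\|S\|$, and the lemma follows.
\end{proof}

\subsection{Construction of the coefficients}

\begin{proposition}\label{prop:eig}
For all small $\delta>0$ outside a countable set, there exist smooth positive functions $k,b$ on $\R$, and real functions $k_1,k_2\in C_c^\infty(1,\infty)$, such that
\[
(k,b)=(1+\delta^2,\delta)\ \text{ for }x\le1,\qquad (k,b)=(\tfrac12,\delta)\ \text{ for large }x,
\]
and the following holds.
\begin{enumerate}[\rm(a)]
\item $E(i)=0$, and $E(in)\ne0$ for all integers $|n|\ge2$.
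\item The eigenfunction $(A_*,\Phi_*,q_*)$ for $\lambda=i$ can be normalized so that
\[
\beta q_*=e^{\zeta_1x}+c_2e^{\zeta_2x}\quad\text{for }x\le1,\qquad
\alpha:=\re\zeta_1=\frac{\delta}{16}+O(\delta^2),\quad \re\zeta_2\ge1 .
\]
\item For $\lambda=i$, the numbers $\int\beta\ell_3q_*k_j\,dx$, $j=1,2$, are linearly independent over $\R$.
\end{enumerate}
\end{proposition}

\begin{proof}
We start with step functions depending on $\delta$, $c>1$ and $L>0$. To the right of $x=1$, place three consecutive intervals $I_1,I_2,I_3$, and take
\[
\begin{array}{c|ccccc}
 & x<1 & I_1 & I_2 & I_3 & \text{right of }I_3\\ \hline
\text{length} & \infty & 2\pi/\sqrt3 & 3\pi/2 & L & \infty\\
k & 1+\delta^2 & 3 & 3 & c^2 & 1/2\\
b & \delta & \delta & 1/\delta & \delta & \delta
\end{array}
\]
Normalize $X$ at the right end of $I_3$, and $\ell$ at $x=1$, by \eqref{eigvec}. Then $E(in)$ is real-analytic in $(\delta,c,L)$.

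\step{The limit $\delta\to0$:}
Fix $\lambda=in$ with $n\ge1$. We follow $X$ from right to left. To the right of $I_3$, the stable root satisfies $\delta\zeta\to-\frac12$. So $X\to(0,1,-\frac12)$ at the right end of $I_3$.

In a layer where $(k,b)=(c^2,\delta)$, two roots of \eqref{roots} tend to $\lambda/(1\pm c)$, and the third satisfies $\delta\zeta\to c^2-1$. The eigenvectors \eqref{eigvec} tend to the basis
\[
(1+c,1,0),\qquad(1-c,1,0),\qquad(0,1,c^2-1).
\]
Crossing a length $L$ to the left multiplies each component by $e^{-\zeta L}$, so the third one becomes exponentially small. In the limit, the layer first replaces $(A,\Phi,q)$ by $(A,\Phi-q/(c^2-1),0)$. It then multiplies the two remaining components by $e^{-\lambda L/(1\pm c)}$. The outgoing value of $q$ is $O(\delta)$.

The components of $(0,1,0)$ along $(1\pm c,1,0)$ are $(c\mp1)/(2c)$. Hence, at the left end of $I_3$, $X$ tends to a nonzero multiple of $(1+Z_n,1,0)$, where
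\begin{equation}\label{Zn}
\frac{c+Z_n}{c-Z_n}=\frac{c-1}{c+1}\exp\Big(-\frac{2incL}{c^2-1}\Big).
\end{equation}

In $I_2$ we have $\beta\to0$. The limiting equations are $\Phi'=0$, $A'=\lambda\Phi$ and $\Psi'=\lambda\Psi$. With $z=3\pi in/2$, so that $e^{-z}=i^n$, the vector $(1+Z_n,1,0)$ becomes
\[
(1+Z_n-z,\ 1,\ q_n),\qquad q_n=(1-i^n)Z_n-z .
\]
In $I_1$ the ratio of the two multipliers is $e^{-2\pi in}=1$. So $X(1)$ tends to a nonzero multiple of
\begin{equation}\label{X1}
(1+Z_n-z,\ 1-q_n/2,\ 0),
\end{equation}
and its last component is $O(\delta)$.

For $x<1$, the roots of \eqref{roots} are
\begin{equation}\label{tailroots}
\zeta_1=\frac\lambda2-\frac{\delta\lambda^2}{16}+O(\delta^2),\qquad \zeta_2\sim\sqrt{2\lambda/\delta},\qquad\zeta_3\sim-\sqrt{2\lambda/\delta},
\end{equation}
and $\zeta_3$ is the stable one. Thus $\ell(1)=(1,-2+O(\delta^{1/2}),O(\delta^{-1/2}))$. Combining this with \eqref{X1}, we obtain
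\begin{equation}\label{E0}
\lim_{\delta\to0}E(in)=C_n(c,L)\,\big(Z_n-Z_n^*\big),\qquad Z_n^*=\frac{1+3\pi in}{2-i^n},
\end{equation}
where $C_n$ is smooth and does not vanish. The convergence is locally $C^1$ in $(c,L)$. Indeed, in $I_3$ the two bounded roots, $\delta$ times the third root, and the eigenvectors are all smooth in $(\delta,c)$ up to $\delta=0$.

\step{Choice of $c$ and $L$:}
By \eqref{Zn}, as $L$ varies, $Z_n$ runs with nonzero speed around the circle with diameter $[-c^2,-1]$. A point $Z$ with $\re Z>0$ lies on none of these circles. A point with $\re Z<-1$ lies on exactly one, namely the one with
\begin{equation}\label{circle}
c^2=-\re Z+\frac{(\im Z)^2}{-1-\re Z}.
\end{equation}
If $n\not\equiv1\pmod4$, then $\re Z_n^*>0$. If $n\equiv1\pmod 4$, then
\[
Z_n^*=\frac{2-3\pi n+i(1+6\pi n)}{5},\qquad \re Z_n^*<-1 .
\]
For $n=1$, formula \eqref{circle} gives a value $c_0^2\in(33,35)$. For $n\ge5$ we have $\im Z_n^*\ge2|\re Z_n^*|$, so it gives $c^2\ge3\pi n-2>45$.

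Choose $L_0>0$ such that $Z_1=Z_1^*$ at $(c_0,L_0)$. At this point the limit \eqref{E0} vanishes for $n=1$ and for no $n\ge2$. Moreover, $(c,L)\mapsto Z_1$ is a local diffeomorphism there, since \eqref{circle} recovers $c$ smoothly from $Z_1$, and $\partial_LZ_1\ne0$.

By the implicit function theorem, for small $\delta$ there is a real-analytic curve $(c(\delta),L(\delta))$, tending to $(c_0,L_0)$, on which $E(i)=0$. On this curve $\partial_cE(i)$ and $\partial_LE(i)$ are independent over $\R$. For each $n\ge2$, the restriction of $E(in)$ to the curve is analytic and has a nonzero limit as $\delta\to0$. It therefore has at most countably many zeros. We discard all these values of $\delta$. Negative $n$ follow by conjugation, so (a) holds.

\step{Properties (b) and (c):}
For $x\le1$ the eigenfunction is a combination of the modes $\zeta_1$ and $\zeta_2$. By \eqref{eigvec} and \eqref{tailroots}, $A/\Phi\to0$ for the mode $\zeta_2$. By \eqref{X1} and $Z_1\to Z_1^*$, we have $A/\Phi\to2$ for the eigenfunction at $x=1$. So the mode $\zeta_1$ is present, and \eqref{tailroots} gives (b).

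Put $g=\beta\ell_3q_*$. The first variation of $E(i)$ under a compactly supported change $\dot k$ of $k$ is $-\int g\dot k\,dx$. At a zero of $E(i)$, changes of normalization do not contribute. Up to a common nonzero factor, we thus have
\[
\partial_cE(i)=-2c\int_{I_3}g\,dx,\qquad \partial_LE(i)=-(c^2-\tfrac12)\,g(\sup I_3).
\]
These are independent over $\R$, so the values of the continuous function $g$ on $I_3$ do not lie on one real line through $0$. We can therefore choose $k_1,k_2$, supported in the interior of $I_3$, satisfying (c).

\step{Smoothing:}
Fix $\delta$. Convolve $k$ and $\beta$ with a nonnegative mollifier supported in $(0,s)$, and add $\theta_1k_1+\theta_2k_2$ to $k$. The coefficients are unchanged for $x\le1$ and for large $x$. As $s\to0$ they converge in $L^1$, so $E(i)$ converges in $C^1$ as a function of $\theta\in\R^2$. By (c), there is $\theta(s)\to0$ for which $E(i)=0$.

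The constant $\Lambda$ of Lemma \ref{lem:high} is independent of small $s$. The finitely many conditions $E(in)\ne0$ for $2\le|n|\le\Lambda$ persist by continuity, as do (b) and (c).
\end{proof}

\subsection{The periodic linear problem}
Take the coefficients of Proposition \ref{prop:eig}, and set
\[
q^\flat(t,x)=\re\big(e^{it}q_*(x)\big),\qquad \mathbf k=(k_1,k_2).
\]
Then $q^\flat\in\cH$ solves \eqref{L} with zero sources. Here and below, saying that $q$ solves \eqref{L} means that it does so with some $A,\Phi\in\cH$.

\begin{lemma}\label{lem:inv}
There is a bounded linear map $\mathcal S:\cH\times\cH\to\cH\times\R^2$ with the following property. If $(q,\vartheta)=\mathcal S(T_1,T_2)$, then $\av q(0)=0$, and $q$ solves \eqref{L} with
\[
S_1=T_1,\qquad S_2=T_2+(\vartheta\cdot\mathbf k)\beta q^\flat .
\]
\end{lemma}

\begin{proof}
Expand in Fourier series in $t$. For $|n|\ge2$, \eqref{ODE} is uniquely solvable by Proposition \ref{prop:eig}(a). The $L^2$ bound is uniform in $n$ by Lemma \ref{lem:high}. Differentiating \eqref{ODE} in $x$ adds only lower derivatives of $q$, with bounded coefficients independent of $n$, to $S_1$ and $S_2$. So the bound is also uniform in $H^j(\R)$ for $j\le5$.

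For $n=1$, Proposition \ref{prop:eig}(c) determines a unique $\vartheta$ for which the source is annihilated by $\ell$. We take the solution orthogonal to the kernel, and its conjugate for $n=-1$.

For $n=0$ the equation is $\av q'=(k-1)\beta\av q+\av{T_2}$. Its coefficient is a positive constant near $-\infty$ and a negative constant near $+\infty$. So the solution with $\av q(0)=0$ is bounded in $H^5$ by the source. Plancherel's theorem completes the proof.
\end{proof}

\section{Proof of Proposition \ref{prop:front}}\label{sec:front}

\subsection{The averaged equation}
Fix $F\in C^\infty(\R)$ such that
\begin{equation}\label{F}
\begin{gathered}
F(w)=-w\ \text{ for }|w|\le1,\qquad F(w)=w\ \text{ for }|w|\ge4,\\
F<0\text{ on }(0,2),\qquad F>0\text{ on }(2,\infty),\qquad F'(2)>0,\qquad F''(2)>0,\\
F(w)+F(-w)\ge0,\ \text{ and this sum is not identically zero}.
\end{gathered}
\end{equation}
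For instance, take an odd function with the properties in the first two lines, and add a nonnegative bump supported in $(-4,-1)$. Put
\[
G(w)=F(w)-w,\qquad \bar F(M,a)=\av{F(M+a\cos t)} .
\]
Near $v=0$, the function $f$ will be a rescaled copy of $F$. Equation \eqref{avg} then reduces to
\begin{equation}\label{M0}
\frac{dM_0}{dY}=\bar F(M_0,e^{Y/16}),\qquad M_0(Y)=0\ \text{ for }Y\le0 .
\end{equation}
This is consistent, since $\bar F(0,a)=0$ for $a\le1$. The solution is global because $F$ is Lipschitz. The next lemma says that the oscillation carries the mean across the interval $(0,2)$, where $F<0$.

\begin{lemma}\label{lem:avg}
There is $Y_2>0$ such that $M_0(Y_2)\ge e^{Y_2/16}+7$.
\end{lemma}

\begin{proof}
By the last line of \eqref{F}, $\bar F(0,a)\ge0$, with strict inequality for $a\ge4$. By comparison, $M_0\ge0$, and $M_0(Y)>0$ for large $Y$.

The measure of $\{t\in\T:|M+a\cos t|\le4\}$ tends to zero as $a\to\infty$, uniformly in $M$. Hence $\partial_M\bar F=1+\av{G'(M+a\cos t)}\ge\frac12$ for large $a$. It follows that $M_0'\ge M_0/2$ for large $Y$, so $M_0$ grows faster than $e^{Y/16}$.
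\end{proof}

We now take $\delta$ as in Proposition \ref{prop:eig}. It will be required to be small, depending only on $F$. In particular, we assume $\delta/32\le\alpha\le\delta/8$ and $\delta^2\|F'\|_{L^\infty}<1$. Afterwards we take a parameter $R$ large. Constants $C$ depend only on $F$. Constants $C_\delta$ may also depend on $\delta$ and on the coefficients, but not on $R$. The symbol $o(1)$ refers to $R\to\infty$ with $\delta$ fixed.

\subsection{Construction of the pressure and the viscosity}\label{sec:laws}
For small $\theta\in\R^2$ let $k_\theta=k+\theta\cdot\mathbf k$, and define
\[
D_\theta(x)=\exp\int_0^x(k_\theta-1)\beta,\qquad V_\theta(x)=\int_{-\infty}^x\beta D_\theta .
\]
Then $V_\theta$ increases from $0$ to a finite limit $v_+=v_+(\theta)$. Define functions of $v$ by
\[
b_\theta(V_\theta(x))=b(x),\qquad f_\theta'(V_\theta(x))=k_\theta(x)-1,\qquad f_\theta(0)=0,
\]
extending $b_\theta$ and $f_\theta'$ by constants outside $(0,v_+)$. They are smooth on $\R$, because $k_\theta$ and $b$ are constant near $\pm\infty$. If $B_\theta$ is a primitive of $b_\theta$, then
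\[
B_\theta(V_\theta)'=D_\theta=f_\theta(V_\theta).
\]
So $V_\theta$ is a stationary solution of \eqref{R}, and $f_\theta>0$ on $(0,v_+)$, $f_\theta(v_+)=0$, $f_\theta'(v_+)=-\frac12$. On the left we have the explicit formulas
\begin{equation}\label{left}
V_\theta(x)=\delta^{-2}e^{\delta x}\ \text{ for }x\le1,\qquad f_\theta(v)=\delta^2v,\quad b_\theta(v)=\delta\ \text{ for }v\le\delta^{-2}e^{\delta}.
\end{equation}

Given a small $q$, define $v$ and $N_1,N_2$ by
\begin{equation}\label{N}
B_\theta(v)=B_\theta(V_\theta)+q,\qquad v-V_\theta=\beta q+N_1,\qquad f_\theta(v)-f_\theta(V_\theta)=(k_\theta-1)\beta q+N_2 .
\end{equation}
Each $N_j$ is a smooth function of $(\theta,x,q)$ which vanishes to second order at $q=0$. For small $q$, it vanishes for $x\le0$ and for large $x$. Hence
\begin{equation}\label{quad}
\|N_1\|_\cH+\|N_2\|_\cH\le C_\delta\|q\|_\cH^2
\end{equation}
when $\theta$ and $\|q\|_\cH$ are small.

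For parameters $\theta$ and $\eta>0$ still to be found, our constitutive laws are
\begin{equation}\label{laws}
b=b_\theta,\qquad f(v)=f_\theta(v)+\delta^2\eta\,G(v/\eta),\qquad p(v)=-v-f(v).
\end{equation}
If $\eta$ is small, then $f(v)=\delta^2\eta F(v/\eta)$ for $v\le\delta^{-2}$, and $f=f_\theta$ for $v\ge4\eta$. So $p'<0$, and \eqref{shape} holds with $v_0=2\eta$. With these laws, $v$ solves \eqref{R} provided that $q$ solves \eqref{L} with
\begin{equation}\label{goal}
S_1=N_1,\qquad S_2=N_2+(\theta\cdot\mathbf k)\beta q+\delta^2\eta\,G(v/\eta).
\end{equation}

\subsection{The fixed point argument}
The last term in \eqref{goal} will act only far to the left. There we use the variable $y=x+R$, and we set $y_1=-32/\delta$ and $y_2=Y_2/\delta$.

Let $\Delta$ be the symbol for $(k,b)=(1+\delta^2,\delta)$. Let $K$ be the Fourier multiplier with symbol $-\delta^2\xi^2/\Delta(n,\xi)$ for $n\ne0$, and $0$ for $n=0$. By Lemma \ref{lem:symbol},
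\begin{equation}\label{Kbound}
\|Kh\|_\cH\le3\delta\|h\|_\cH,\qquad \|e^{c_*y}Kh\|_\cH\le C_\delta\|e^{c_*y}h\|_\cH .
\end{equation}
For these constant coefficients, $q=\delta Kh$ solves \eqref{L} with $S_1=0$ and $S_2=\delta^2Ph$. The corresponding $A$ and $\Phi$ are given by the multipliers $in\delta^2/\Delta$ and $i\xi\delta^2/\Delta$, so they belong to $\cH$.

Consider the closed, bounded, convex set
\[
\cK=\left\{(h,r,\vartheta)\in\cH\times\cH\times\R^2:\
\begin{aligned}
&h=0\text{ for }y\ge y_2,&&\|h\|_\cH\le\delta^{-3/4},\\
&\av r=0\text{ for }x\le0,&&\|r\|_\cH+|\vartheta|\le1/R
\end{aligned}\right\}.
\]
Here $h$ is a function of $(t,y)$ and $r$ is a function of $(t,x)$. We construct a map $(h,r,\vartheta)\mapsto(\hat h,\hat r,\hat\vartheta)$ from $\cK$ to itself. All estimates below are uniform on $\cK$.

\step{The oscillation:}
For $y\le R$, put
\begin{equation}\label{wo}
w^\circ(t,y)=\delta^{-1}\big(e^{\alpha R}q^\flat+r\big)(t,y-R)+(Kh)(t,y).
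\end{equation}
Then $\av{w^\circ}=0$. By Proposition \ref{prop:eig}(b),
\begin{equation}\label{wo2}
w^\circ=e^{\alpha y}\cos\big(t+(y-R)\im\zeta_1\big)+Kh+\mathrm e_R ,
\end{equation}
where $\mathrm e_R$ comes from $r$ and from the mode $\zeta_2$. That mode and its derivatives are bounded by $C_\delta e^{-(\delta-\alpha)R}e^{\delta y}$ for $y\le R$. With $\Omega=\T\times(-\infty,y_2+1)$, we therefore have
\begin{equation}\label{err}
\|Kh\|_\cH\le3\delta^{1/4},\qquad\|\mathrm e_R\|_{H^5(\Omega)}=o(1),\qquad|\mathrm e_R|\le o(1)(1+e^{\delta y})\ \text{ for }y\le R .
\end{equation}

\step{The mean:}
Let $M(y)$ be the solution on $(-\infty,R]$ of
\begin{equation}\label{M}
M'=\delta\av{F(M+w^\circ)},\qquad M(y_1)=0,
\end{equation}
and put $w=M+w^\circ$. For $y\le y_1$ we have $e^{\alpha y}\le e^{-1}$, so $|w^\circ|\le1$ and $\av{F(w^\circ)}=0$. Hence $M=0$ there.

On $[y_1,y_2]$ use the variable $Y=\delta y$. By \eqref{wo2}, \eqref{err} and $\alpha/\delta=\frac1{16}+O(\delta)$, equation \eqref{M} reads
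\[
\frac{dM}{dY}=\bar F(M,e^{Y/16})+O(\delta^{1/4}),\qquad-32\le Y\le Y_2,
\]
once $R$ is large. Gronwall's lemma gives $|M(y)-M_0(\delta y)|\le C\delta^{1/4}$ on $[y_1,y_2]$. Define
\[
m=M(y_2)e^{-Y_2},\qquad\text{so that }C^{-1}\le m\le C .
\]
For $y_2\le y\le R$, Lemma \ref{lem:avg} and \eqref{wo2}--\eqref{err} give
\[
me^{\delta y}\ge(e^{Y_2/16}+6)e^{\delta(y-y_2)},\qquad|w^\circ|\le(e^{Y_2/16}+1)e^{\delta(y-y_2)} .
\]
So $me^{\delta y}+w^\circ\ge5$ on this interval. Since $F$ is the identity on $[4,\infty)$, the function $me^{\delta y}$ solves the equation in \eqref{M} there. By uniqueness,
\begin{equation}\label{exit}
M(y)=me^{\delta y}\quad\text{and}\quad G(w)=0\qquad\text{for }y_2\le y\le R .
\end{equation}

\step{The new source:}
Define
\[
\hat h=G(w),\qquad \wt M=M-me^{\delta y}\qquad\text{for }y\le R,
\]
and extend both by zero for $y>R$. By \eqref{exit}, both vanish for $y\ge y_2$. By \eqref{M},
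\begin{equation}\label{Mt}
\wt M'=\delta\wt M+\delta\av{\hat h}\qquad\text{on }\R .
\end{equation}

On $\Omega$ we have $|w|\le C$, $\|w^\circ\|_{H^5}\le C\delta^{-1/2}$ and $\|M\|_{L^2}\le C\delta^{-1/2}$. Since $F(0)=0$, Moser's composition estimate and \eqref{M} give
\[
\|M'\|_{H^4(\Omega)}\le C\delta\|w\|_{H^4(\Omega)}\le C\delta\big(\|M\|_{H^4(\Omega)}+\delta^{-1/2}\big).
\]
For small $\delta$, it follows that $\|M\|_{H^5(\Omega)}\le C\delta^{-1/2}$. As $G(0)=0$, the same composition estimate yields
\[
\|\hat h\|_\cH\le C\delta^{-1/2}\le\delta^{-3/4},\qquad\|\wt M\|_{H^5(\R)}\le C_\delta .
\]
This is the last smallness condition on $\delta$, which is now fixed.

\step{The remainder and the parameters:}
Set
\begin{equation}\label{ansatz}
\begin{gathered}
\eta=\frac{e^{-\delta R}}{\delta^2m},\qquad\theta=e^{-\alpha R}\vartheta,\qquad q^\natural(t,x)=\delta\,(Kh+\wt M)(t,x+R),\\
q=\eta\,\big(e^{\alpha R}q^\flat+q^\natural+r\big).
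\end{gathered}
\end{equation}
Then $\|q\|_\cH\le C_\delta\eta e^{\alpha R}=o(1)$, so \eqref{N} defines $v$, $N_1$ and $N_2$. Let
\[
\begin{aligned}
T_1&=\eta^{-1}N_1+(\beta-\delta^{-1})q^\natural,\\
T_2&=\eta^{-1}N_2+\big((k-1)\beta-\delta\big)q^\natural+(\theta\cdot\mathbf k)\beta(q^\natural+r),
\end{aligned}
\]
and define $(\hat r,\hat\vartheta)=\mathcal S(T_1,T_2)$ by Lemma \ref{lem:inv}.

Both $T_1$ and $T_2$ vanish for $x\le0$. So $\av{\hat r}'=\delta\av{\hat r}$ there, and $\av{\hat r}(0)=0$ gives $\av{\hat r}=0$ for $x\le0$.

By \eqref{quad}, the terms $\eta^{-1}N_j$ have norm at most $C_\delta\eta e^{2\alpha R}\le C_\delta e^{-(\delta-2\alpha)R}$. For $x\ge0$ we have $\wt M(x+R)=0$. The weighted bound in \eqref{Kbound} then shows that $q^\natural$ has norm at most $C_\delta e^{-c_*R}$ in $H^5(\T\times(0,\infty))$. Altogether,
\[
\|\hat r\|_\cH+|\hat\vartheta|\le C_\delta\big(e^{-(\delta-2\alpha)R}+e^{-c_*R}\big)\le1/R
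\]
for large $R$. We fix such an $R$. Then $(\hat h,\hat r,\hat\vartheta)\in\cK$.

\step{Existence of a fixed point:}
The set $\cK$ is compact and metrizable in the weak topology. Along a weakly convergent sequence in $\cK$, the functions $w^\circ$ converge locally uniformly, by the compact Sobolev embedding. Then $M$ converges locally uniformly, and $m,\eta,\theta$ converge. Consequently $\hat h,T_1,T_2$ converge locally uniformly. They are bounded in $\cH$, so they converge weakly, and so does $\mathcal S(T_1,T_2)$. Our map is therefore weakly continuous. By the Schauder--Tychonoff theorem it has a fixed point $(h,r,\vartheta)$.

\subsection{Conclusion}
Take the fixed point, define $\eta,\theta,q$ by \eqref{ansatz}, and use the laws \eqref{laws}. We check \eqref{goal}.

For $x\le0$, \eqref{left} gives $V_\theta=\eta me^{\delta y}$ and $v=V_\theta+q/\delta$. By \eqref{wo} and \eqref{ansatz},
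\[
v/\eta=me^{\delta y}+\wt M+w^\circ=w .
\]
For $x\ge0$ we have $v\ge\delta^{-2}-o(1)>4\eta$. Since $h=\hat h$, it follows that
\[
G(v(t,x)/\eta)=h(t,x+R)\qquad\text{for all }(t,x).
\]

By \eqref{Mt} and the definition of $K$, the function $q^\natural$ solves \eqref{L} for the constant coefficients $(1+\delta^2,\delta)$, with $S_1=0$ and $S_2=\delta^2h(t,x+R)$. For the actual coefficients, it therefore solves \eqref{L} with
\[
S_1=-(\beta-\delta^{-1})q^\natural,\qquad S_2=\delta^2h(t,x+R)-\big((k-1)\beta-\delta\big)q^\natural .
\]
The function $r$ solves \eqref{L} with sources $T_1$ and $T_2+(\vartheta\cdot\mathbf k)\beta q^\flat$, and $q^\flat$ solves it with no source. Adding these equations with the weights in \eqref{ansatz} gives exactly \eqref{goal}.

Hence $v$ and $u=-v+\Phi_t$ form a $2\pi$-periodic solution of \eqref{NSb} in the moving frame. We have $v-V_\theta\in\cH$ and $\Phi_t\in H^4(\T\times\R)$. So the solution is $C^2$, and it tends to $(0,0)$ and $(v_+,-v_+)$ as $x\to\mp\infty$, uniformly in $t$.

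It remains to prove that the convergence is exponential. In a neighborhood of each end state, $p$ is affine and $b=\delta$, with $-p'=1-\delta^2$ on the left and $-p'=\frac12$ on the right. For large $|x|$, the mean $\av v$ thus solves the linear equation $\delta\av v'=f(\av v)$. It vanishes identically on the left and converges exponentially on the right.

On each tail, $Pv\in\cH$ satisfies $\mathcal L(Pv)=0$ with the corresponding constants. Let $\chi(x)$ be a smooth cutoff to that tail. Then $\mathcal L(\chi Pv)$ lies in $H^3$, has compact support and has zero mean in $t$. By \eqref{strip}, $e^{c|x|}\chi Pv\in H^5$ for some $c>0$. Integrating $\Phi_{tx}=v_t$ from the corresponding infinity gives exponential decay of $\Phi_t$ in $H^4$. The Sobolev embedding now shows that the solution is a front. \qed

\section{Proof of Proposition \ref{prop:glue}}\label{sec:glue}

We return to the original coordinates. The fronts may be unstable, so we do not solve an initial value problem. We construct a right inverse of the linearized operator with arbitrarily small exponential loss, and let it determine the initial value.

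For $W=(\phi,\psi)$ and a background $U=(v,u)$ with $v_t=u_x$, write $k=-p'(v)$, $b=b(v)$ and
\[
L_UW=\big(\phi_t-\psi_x,\ \ \psi_t-(k\phi+b_t\phi+b\psi_x)_x\big).
\]
For $\omega>0$, let $\cX$ and $\cY$ be the spaces of functions on $[0,T]$ with norms
\[
\begin{aligned}
\|W\|_\cX^2&=\sup_{t}e^{-2\omega t}\|W\|_{H^1}^2+\int_0^Te^{-2\omega t}\big(\|W\|_{H^1}^2+\|\psi_{xx}\|_{L^2}^2\big)dt,\\
\|g\|_\cY^2&=\int_0^Te^{-2\omega t}\big(\|g_1\|_{H^1}^2+\|g_2\|_{L^2}^2\big)dt ,
\end{aligned}
\]
where elements of $\cX$ are continuous in $t$ with values in $H^1$.

\subsection{Estimates for a single front}

\begin{lemma}\label{lem:right}
Let $U$ be a front. For every $\omega>0$ outside a countable set, there is a linear map $\cR:\cY\to\cX$ with $L_U\cR g=g$, whose norm is bounded independently of $T$.
\end{lemma}

\begin{proof}
Let $\sigma$ be the speed of the front and $\tau$ a period. The system $L_UW=g$ couples an ordinary differential equation for $\phi$ to a uniformly parabolic equation for $\psi$. The usual iteration shows that its Cauchy problem is well posed in $H^1$, and that on any interval $I=[t_0,t_0+\tau]$,
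\begin{equation}\label{local}
\sup_I\|W\|_{H^1}+\|\psi_{xx}\|_{L^2(I;L^2)}\le C\big(\|W(t_0)\|_{H^1}+\|g\|_{L^2(I;H^1\times L^2)}\big).
\end{equation}

Let $g=0$, and put $\rho=e^{-c|x-\sigma t|}$. For small $c>0$, the first derivatives of $k$ and $b$, and also $b_{tx}$, are $O(\rho)$. The linearized effective velocity $\wt\psi=\psi-(b\phi)_x$ satisfies $\wt\psi_t=(k\phi)_x$. Integration by parts gives
\[
\begin{aligned}
\frac12\frac d{dt}\int(k\phi^2+\psi^2)&=-\int b\psi_x^2-\int b_t\phi\psi_x+\frac12\int k_t\phi^2,\\
\frac12\frac d{dt}\int(k\phi^2+\wt\psi^2)&=-\int(k\phi)_x(b\phi)_x+\frac12\int k_t\phi^2,\\
\frac12\frac d{dt}\int\psi_x^2&\le-c\int\psi_{xx}^2+C\int\big(\phi_x^2+\psi_x^2+\rho\phi^2\big).
\end{aligned}
\]
Add the first two lines and a small multiple of the third. The resulting energy is equivalent to $\|W\|_{H^1}^2$, and its derivative is at most $C\int\rho\phi^2$.

Define the period map on $H^1\times H^1$ by $\Pi W(0)=W(\tau,\cdot+\sigma\tau)$. We have shown that
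\[
\|\Pi^nW(0)\|_{H^1}^2\le C\|W(0)\|_{H^1}^2+C\int_0^{n\tau}\!\!\int\rho\phi^2\,dx\,dt,
\]
with $C$ independent of $n$. For fixed $n$, the map $W(0)\mapsto\rho^{1/2}\phi\in L^2((0,n\tau)\times\R)$ is compact, since $\phi$ is bounded in $H^1((0,n\tau)\times\R)$ and $\rho$ decays. So the last term is at most $\|W(0)\|_{H^1}^2$ on a closed subspace of finite codimension. The essential norm of $\Pi^n$ is therefore bounded independently of $n$, and the essential spectral radius of $\Pi$ is at most $1$. By the analytic Fredholm theorem, the spectrum of $\Pi$ in $\{|z|>1\}$ is discrete. Hence the circle $|z|=e^{\omega\tau}$ lies in the resolvent set for all but countably many $\omega$.

Given $g\in\cY$, extend it by zero to $t\in\R$. For a solution of $L_UW=g$, the values $W_n=W(n\tau,\cdot+n\sigma\tau)$ must satisfy
\[
W_{n+1}=\Pi W_n+G_n,\qquad n\in\Z .
\]
Here $G_n$ is the translated value at time $(n+1)\tau$ of the solution with source $g$ and zero data at time $n\tau$. Solve this recursion by setting
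\[
\sum_nW_nz^{-n}=(z-\Pi)^{-1}\sum_nG_nz^{-n}\qquad\text{for }|z|=e^{\omega\tau}.
\]
The $W_n$ are real. By Plancherel's theorem and \eqref{local},
\[
\sum_ne^{-2\omega n\tau}\|W_n\|_{H^1}^2\le C_\omega\sum_ne^{-2\omega n\tau}\|G_n\|_{H^1}^2\le C_\omega\|g\|_\cY^2 .
\]
The solutions with data $W_n$ on consecutive periods fit together into one solution. By \eqref{local}, its restriction to $[0,T]$ is the required $\cR g$.
\end{proof}

\subsection{Superposition of the fronts}
The $j$-th front in \eqref{sup} is centered on the line $x=\sigma_jt+jd$. For $t\ge0$ these lines are at distance at least $d$ from one another. Choose a partition of unity $\chi_1,\dots,\chi_N$ on $[0,T]\times\R$, whose first and second derivatives are $O(1/d)$, such that the support of $\chi_j$ stays at distance at least $d/4$ from all lines except the $j$-th. On this support, the difference $\wt U-U_j(t,x-jd)$ and its derivatives up to order two are bounded by
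\[
C\sum_{i\ne j}e^{-c|x-\sigma_it-id|}.
\]
In particular they are $O(e^{-c_1d})$ in $L^\infty_x\cap L^2_x$ there, for some $c_1>0$ depending only on the fronts.

Choose $0<\omega<c_1\kappa/2$ admissible in Lemma \ref{lem:right} for all the fronts. Let $L_j$ and $\cR_j$ be the operator and the right inverse for the translated front $U_j(t,x-jd)$. With $L=L_{\wt U}$,
\[
L\sum_j\chi_j\cR_jg=g+\sum_j[L,\chi_j]\cR_jg+\sum_j\chi_j(L-L_j)\cR_jg .
\]
As maps from $\cX$ to $\cY$, the commutators have norm $O(1/d)$ and the operators $\chi_j(L-L_j)$ have norm $O(e^{-c_1d})$. For large $T$, a Neumann series thus gives a right inverse $\cR$ of $L$, with norm at most $C_\omega$.

The function $\wt U$ solves the first equation of \eqref{NSb} exactly. Hence $U=\wt U+W$ solves \eqref{NSb} if
\[
W=\cR\big(0,\ \mathcal E+\mathcal Q(W)\big),
\]
where $\mathcal E=-\wt u_t-p(\wt v)_x+(b(\wt v)\wt u_x)_x$ and
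\[
\begin{aligned}
\mathcal Q(W)=\partial_x\Big[&-\big(p(\wt v+\phi)-p(\wt v)-p'(\wt v)\phi\big)+\big(b(\wt v+\phi)-b(\wt v)-b'(\wt v)\phi\big)\wt u_x\\
&+\big(b(\wt v+\phi)-b(\wt v)\big)\psi_x\Big].
\end{aligned}
\]
Each front is an exact solution, so the comparison above gives $\|(0,\mathcal E)\|_\cY\le C_\omega e^{-c_1d}$. If $\|\phi\|_{H^1}\le1$, then
\[
\|\mathcal Q(W)\|_{L^2}\le C\|\phi\|_{H^1}\big(\|\phi\|_{H^1}+\|\psi\|_{H^2}\big),
\]
with the corresponding estimate for differences. Thus, as long as $e^{\omega T}\|W\|_\cX$ and $e^{\omega T}\|W'\|_\cX$ are at most $1$,
\[
\|(0,\mathcal Q(W)-\mathcal Q(W'))\|_\cY\le Ce^{\omega T}\big(\|W\|_\cX+\|W'\|_\cX\big)\|W-W'\|_\cX .
\]
Since $e^{\omega T-c_1d}\le e^{-c_1\kappa T/2}$, for large $T$ the contraction principle applies in a ball of radius $C_\omega e^{-c_1d}$ in $\cX$. The resulting solution satisfies
\[
\sup_{0\le t\le T}\|W(t)\|_{H^1}\le C_\omega e^{-c_1\kappa T/2}.
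\]
This proves Proposition \ref{prop:glue}. \qed

\end{document}
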